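\documentclass{amsart}

\usepackage{amscd}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}
\begin{document}

\title{Deformation Rings of Smooth K\"ahler Minimal Models are Algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The aim of this paper is to determine, up to smooth factors, which rings occur
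as deformation rings of compact K\"ahler manifolds with semiample canonical
bundle. For a compact complex manifold $X$ without vector fields, Ran
\cite{R1} expresses the universal deformation ring, order by order, through the
cohomology of the Jacobi complex of $T_X$. This ring is the completed local
ring of the Kuranishi space $(M,0)$ of $X$. Both Ran's description and
Kuranishi's involve infinitely many successive obstructions, and one would like
to know whether these amount to finitely many polynomial equations. Let us call
a germ of complex space {\it $\QQ$-algebraic} if it is isomorphic to the germ,
at some complex point, of a scheme of finite type over $\QQ$. Is $(M,0)$ of this
kind?

If $X$ has an ample line bundle that survives in every deformation, the Hilbert
scheme gives an affirmative answer. Otherwise the standard methods break down,
even for projective $X$. The formal family is in general not effective, so that
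Artin's algebraization theorem \cite{A2} does not apply. Isolated singularities
are algebraic \cite{A1}, but $M$ may be singular everywhere, and by Whitney's
example \cite{W} a nonisolated singularity need not be algebraic in any
coordinates.

Our approach is to show that the nonalgebraic deformations of a minimal model
can be split off from $M$ as a direct factor. Suppose $X$ is K\"ahler and
$K_X$ is semiample, and let $f:X\to Z$ be the Iitaka fibration. Let $\cV^j$ be
the direct image of the sheaf of $j$-vector fields tangent to the fibres of
$f$. Denote by $\fu\subseteq H^1(X,T_X)$ the span of the images of the
contraction maps
\begin{equation}\label{defu}
H^a(Z,\cV^j)\otimes H^{1-a}(X,\Omega_X^{j-1})\to H^1(X,T_X),
\qquad a=0,1,\quad j\geq 1.
\end{equation}
We will see that every element of $\fu$ extends to a vector field on the whole
of $M$, nilpotents included. This leads to the following

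\begin{theorem}\label{main}
Let $X$ be a compact connected K\"ahler manifold with $K_X$ semiample, and let
$(X_t)_{t\in M}$ be its Kuranishi family. Then

(i) there is an isomorphism of germs of (possibly nonreduced) complex spaces
$$M\simeq M_0\times\CC^e$$
in which the second factor has tangent space $\fu$, and
$e\geq h^2(\cO_X)-h^2(\cO_Z)$;

(ii) there are points $t$ arbitrarily close to $0$ such that $X_t$ is
projective and the Kuranishi space of $X_t$ is isomorphic to that of $X$;

(iii) the Kuranishi space of $X$ is $\QQ$-algebraic.
\end{theorem}

By the recently announced abundance theorem for K\"ahler varieties
(see \cite[Lemma 1.5]{HW}), `semiample' can be replaced by `nef'. We make no
use of that theorem.

Part (iii) is not a formal consequence of (ii), since the projective manifold
$X_t$ still has nonalgebraic deformations. We pass from one to the other by
means of a general criterion (Proposition \ref{crit}): a complex space is
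locally $\QQ$-algebraic as soon as the derivations of the abstract field $\CC$
extend to all its local rings. The criterion applies to some further manifolds,
among them all K\"ahler surfaces (cf. Sect. 5). We do not settle the question
for arbitrary K\"ahler or projective manifolds, nor for singular minimal
models.

Here are three consequences of the theorem.

(i) Up to smooth factors, the Kuranishi spaces of K\"ahler manifolds with
semiample canonical bundle are {\it exactly} the $\QQ$-algebraic germs. Indeed,
by Vakil's theorem \cite{Va} all such germs occur already for surfaces with
ample canonical bundle.

(ii) Every irreducible or embedded component of $M$ has dimension at least
$h^2(\cO_X)-h^2(\cO_Z)$. Moreover, projective fibres are dense in every subset
of $M$ defined by a condition on the analytic type of $(M,t)$.

(iii) If $K_X$ is trivial, then $a=0$, $j=\dim X$ in \eqref{defu} gives
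$\fu=H^1(T_X)$, so $M$ is smooth. Thus part (i) extends the
Bogomolov--Tian--Todorov theorem to every nonnegative Kodaira dimension.

The closest earlier work is that of Hacon and Wang \cite{HW}, who prove that
K\"ahler minimal models, singular ones included, have algebraic
approximations; the case of Kodaira dimension zero is in \cite{BGL}. They
construct one deformation, over a smooth base, out of vertical vector fields
and bivectors (for deformations defined by bivectors see also Hitchin
\cite{Hi}). Our Proposition \ref{take} is the smooth case of their Lemma 2.1
and goes back to Takegoshi \cite{T}, and the argument for Proposition
\ref{proj} is essentially the one in their Section 4. What we add is that these
tensors persist along {\it every} deformation of $X$, including the obstructed
ones, together with the resulting product structure and algebraicity of $M$.
The use of Deligne's theorem for this purpose is modelled on Ran's
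$T^1$-lifting argument \cite{R2}. Proposition \ref{levine} is a version over
arbitrary artin rings of a theorem of Levine \cite{Le} (see also \cite{CP}),
and Proposition \ref{split} is a version of Koll\'ar's decomposition
\cite{Ko}. Descent by means of derivations is a familiar idea in differential
algebra, cf. \cite{Bu}.

\section{Derivations}

Throughout the paper $A$ denotes an artin local $\CC$-algebra with residue field
$\CC$, and $X_A$ a flat deformation of $X$ over $A$. Forms and vector fields on
$X_A$ are taken relative to $A$. A family $(X_t)_{t\in M}$ is {\it versal} at
$t$ if the following holds for every surjection $A\to A'$ and every deformation
$X_{t,A}$ of $X_t$: any homomorphism $\cO_{M,t}\to A'$, together with an
identification of the induced deformation with $X_{t,A'}$, lifts to $A$. The
Kuranishi family is versal at all points near $0$ \cite{Bi}.

Call a local $\CC$-algebra $(R,\fm)$ {\it absolute} if, for every derivation
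$\eta$ of the field $\CC$ and every $k$, there is a derivation $R\to R/\fm^k$
extending $\eta$. For noetherian $R$ this depends only on the completion, and it
is unaffected by adjoining power series variables.

\begin{lemma}\label{abs}
If a family of compact manifolds over $M$ is versal at $t$ and $X_t$ is
projective, then $R=\cO_{M,t}$ is absolute.
\end{lemma}

\begin{proof}
Put $R_k=R/\fm^k$. By GAGA the induced deformation is a smooth proper
$R_k$-scheme $X_k$. Let $A$ be the ring $R_k[\epsilon]/(\epsilon^2)$, made into a
$\CC$-algebra by $c\mapsto c+\epsilon\eta(c)$. Then $A\to R_k$ is a surjection of
$\CC$-algebras. Base change of $X_k$ along the inclusion of rings
$R_k\subset A$ gives a smooth proper $A$-scheme that restricts to $X_k$. By
versality $R\to R_k$ lifts to a $\CC$-algebra homomorphism $R\to A$. The
coefficient of $\epsilon$ in it is the required derivation.
\end{proof}

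\begin{propo}\label{crit}
Let $S$ be a complex space all of whose local rings are absolute. Then every
germ of $S$ is $\QQ$-algebraic.
\end{propo}

To prove this, let $S$ be defined near $0\in\CC^n$ by $F=(F_1,\dots,F_m)$. Put
$\cO=\CC\{z_1,\dots,z_n\}$ and
$$N=\cO^m\Big/\Big(\sum_k F_k\cO^m+\sum_i\cO\,\partial_iF\Big).$$
Let $\delta:\cO\to\Gamma$ be the universal derivation of the abstract ring $\cO$
over $\QQ[z]$. The homomorphism $\QQ[z]\to\cO$ is regular, so by Popescu's
theorem \cite{P} $\cO$ is a filtered direct limit of smooth $\QQ[z]$-algebras. In
particular $\Gamma$ is a flat $\cO$-module. The vector $\delta F\in\Gamma^m$ has
a class in $N\otimes_\cO\Gamma$.

\begin{lemma}\label{kappa}
The class of $\delta F$ in $N\otimes_\cO\Gamma$ is zero.
\end{lemma}

\begin{proof}
Let $\fp$ be an associated prime of $N$ and $K$ the fraction field of
$\cO/\fp$. Consider the Taylor homomorphism
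$$\tau:\cO\to K[[h_1,\dots,h_n]],\qquad
\tau(g)=\sum_\alpha(\partial^\alpha g \bmod\fp)\,h^\alpha/\alpha!.$$
Fix $l\geq 0$ and set $\Lambda_l=K[[h]]/(h)^{l+1}$ and
$N_l=N\otimes_{\cO,\tau}\Lambda_l$. We let derivations of a field act on power
series through their coefficients. We first claim that
\begin{equation}\label{eta}
\eta(\tau F)=0\quad\text{in } N_l\qquad\text{for every derivation }\eta
\text{ of }K.
\end{equation}
At any point $y\in S$, a derivation $\cO_{S,y}\to\cO_{S,y}/\fm^{l+1}$ extending a
derivation $\eta$ of $\CC$ has the form $\eta+\sum v_i\partial/\partial h_i$,
where $h=z-y$. It kills $F$. Hence, modulo $(h)^{l+1}$,
\begin{equation}\label{point}
\eta(F(y+h))\in\sum_kF_k(y+h)\,\CC[[h]]^m+\sum_i\CC[[h]]\,\partial_iF(y+h).
\end{equation}
The $\partial^\alpha F_k$ with $|\alpha|\leq l+1$ generate a countable
$\QQ$-subalgebra of $\cO/\fp$. Let $K_0$ be its fraction field. Evaluation at a
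very general point $y$ of $V(\fp)\subseteq S$ embeds $K_0$ in $\CC$, and each
derivation $\eta$ of $K_0$ then extends to $\CC$. Condition \eqref{point} says that
a system of linear equations with coefficients in $K_0$ is solvable in $\CC$,
hence in $K_0$. Every derivation $K_0\to K$ is a $K$-linear combination of
derivations of $K_0$, so \eqref{eta} follows.

Next, let $\theta:\cO\to K$ be a derivation over $\QQ[z]$ and put
$$\tilde\theta(g)=\sum_\alpha\theta(\partial^\alpha g)\,h^\alpha/\alpha!
\ \in\Lambda_l.$$
This is a derivation over $\QQ[z]$, so it defines an $\cO$-linear map
$\Gamma\to\Lambda_l$, which reduces to $\theta$ modulo $(h)$. As $V(\fp)$ is
generically smooth, the gradient map $\fp/\fp^2\otimes K\to K^n$ is injective.
Thus there are $c_i\in K$ such that $\theta-\sum c_i\partial_i$ kills $\fp$, and so
comes from a derivation $\eta$ of $K$. By \eqref{eta},
$$\tilde\theta(F)=\eta(\tau F)+\sum c_i\,\tau(\partial_iF)=0\quad\text{in }N_l.$$
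Choose elements $e_\nu\in\Gamma$ giving a basis of $K\otimes\Gamma$. They
generate $\Lambda_l\otimes\Gamma$, because $(h)$ is nilpotent. So the image of
$\delta F$ in $N_l\otimes_\cO\Gamma$ is a finite sum $\sum n_\nu\otimes e_\nu$.
Take $\theta_\mu$ dual to the $e_\nu$ that occur. Then
$\sum_\nu\tilde\theta_\mu(e_\nu)n_\nu=\tilde\theta_\mu(F)=0$, and the matrix
$(\tilde\theta_\mu(e_\nu))$ is the identity modulo $(h)$. Hence $\delta F$
vanishes in $N_l\otimes_\cO\Gamma$.

Since $\Gamma$ is flat, it remains to see that for large $l$ the module $N$ injects
into the sum of the $N_l$ over all its associated primes. By primary
decomposition, $N$ embeds in a finite sum of quotients $Q$, each having a single
associated prime $\fp$. Such a $Q$ embeds in $Q_\fp$, which has finite length. The
local homomorphism $\tau:\cO_\fp\to K[[h]]$ takes a regular system of parameters
to elements with independent linear parts, so it is faithfully flat. The kernels
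of $Q_\fp\to Q\otimes\Lambda_l$ therefore form a decreasing chain with
intersection zero, and they vanish for large $l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
We combine Popescu's theorem with the path method of Thom and Mather. By the
lemma there are a smooth $\QQ[z]$-algebra $B$, a homomorphism $B\to\cO$ and a lift
$G\in B^m$ of $F$ such that $dG=0$ in $N\otimes_B\Omega_{B/\QQ[z]}$. After
localizing, $B$ is \'etale over a polynomial ring $\QQ[z,t]$, where
$t=(t_1,\dots,t_s)$. We may then regard its elements as holomorphic functions of
$(z,t)$, the map $B\to\cO$ being a substitution $t=t^0(z)$. The vanishing of
$dG$ says that the columns of $G_t(z,t^0(z))$ are zero in $N$. Thus the matrix
equation
\begin{equation}\label{abc}
G_t=(G_z+G_t\,b)\,a+\sum_kG_k\,c_k
\end{equation}
has a solution $(a,b,c_k)$ over $\cO$ with $b=\partial t^0/\partial z$.

This solution is a homomorphism to $\cO$ from a finitely generated $B$-algebra.
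It factors through a smooth $\QQ[z]$-algebra $B'$, which we may take \'etale over
some $\QQ[z,u]$. So $t,a,b,c_k$ become holomorphic functions of $(z,u)$
satisfying \eqref{abc} identically, and the original solution is recovered by a
substitution $u=u^0(z)$.

Fix a small closed polydisc about $0$. Choose a polynomial map $u^1(z)$ with
coefficients in $\QQ(i)$ that is very close to $u^0$ there in the $C^1$ norm. For
$0\leq\lambda\leq 1$ put
$$u^\lambda=(1-\lambda)u^0+\lambda u^1,\qquad
t^\lambda(z)=t(z,u^\lambda(z)),\qquad F^\lambda(z)=G(z,t^\lambda(z)).$$
Substituting $u^\lambda$ in \eqref{abc} gives
$$G_t\,(1-E)=(\partial_zF^\lambda)\,a+\sum_kF_k^\lambda c_k,\qquad
E=(b-\partial_zt^\lambda)\,a.$$
The matrix $E$ is zero if $u^1=u^0$, so it is uniformly small. Therefore
$$\partial_\lambda F^\lambda=G_t\,\partial_\lambda t^\lambda
=(\partial_zF^\lambda)\,v_\lambda+C_\lambda F^\lambda,$$
where $C_\lambda$ is a holomorphic matrix and
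$v_\lambda=a(1-E)^{-1}\partial_\lambda t^\lambda$ is a uniformly small holomorphic
vector field. The flow $\Phi_\lambda$ of $-v_\lambda$ exists near $0$ for
$0\leq\lambda\leq1$, and $F^\lambda\circ\Phi_\lambda$ satisfies a homogeneous
linear differential equation in $\lambda$. So $F^1\circ\Phi_1=UF$ with $U$ an
invertible holomorphic matrix. Thus $(S,0)$ is isomorphic to the germ of
$\{F^1=0\}$ at $\Phi_1(0)$. This is a germ of the scheme defined in
${\rm Spec}\,(B'\otimes\QQ(i))$ by $u=u^1(z)$ and $G=0$.
\end{proof}

\section{Vertical tensors}

Let $\psi:Y_A\to\PP_A$ be a morphism from a deformation of a manifold $Y$ to a
projective space. We call a form $\beta$ on $Y_A$ {\it vertical} if
$dg\wedge\beta=0$ for all local functions $g$ pulled back from $\PP$. We call a
polyvector field $\pi$ {\it vertical} if $dg\ctr\pi=0$ for all such $g$. The same
terms apply to tensors with values in a line bundle. The two notions correspond
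under $\Lambda^jT\simeq\Omega^{n-j}\otimes K^{-1}$, where $n=\dim Y$.

\subsection{Forms}
Let $Y$ be a compact K\"ahler manifold. The de Rham complex of $Y_A$ resolves
the constant sheaf $A$. By Deligne's theorem (\cite[Th\'eor\`eme 5.5]{D}, whose
proof needs only the degeneration for $Y$ itself), the modules
$H^q(\Omega^p_{Y_A})$ are free and compatible with base change, and the Hodge
spectral sequence degenerates. In particular
$H^q(\Omega^p_{Y_A})\to H^q(\Omega^p_Y)$ is onto, and $H^0(\Omega^p_{Y_A})$ is a
free direct summand of $H^p(Y,\CC)\otimes A$.

\begin{lemma}\label{ker}
Let $Y'_A\to Y_A$ be a morphism of deformations of compact K\"ahler manifolds.
Every holomorphic $p$-form on $Y$ with zero pullback to $Y'$ lifts to one on
$Y_A$ with zero pullback to $Y'_A$.
\end{lemma}

\begin{proof}
The pullback $u:H^p(Y,\CC)\otimes A\to H^p(Y',\CC)\otimes A$ comes from a complex
linear map, say of rank $r$. So its minors of size $r+1$ vanish in any bases. Let
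$u_1$ be its restriction to holomorphic forms and $u_2$ the induced map on the
quotients. By the Hodge decomposition, their ranks $r_1,r_2$ modulo $\fm_A$
add up to $r$. In suitable bases
$u_i={\rm diag}(I_{r_i},U_i)$. As $u$ is block triangular, each entry of $U_1$ is a
minor of $u$ of size $r+1$. Thus $U_1=0$, which proves the lemma.
\end{proof}

\begin{lemma}\label{vert}
Let $Y$ be compact K\"ahler, and suppose $\psi:Y_A\to\PP_A$ maps no component of
$Y$ into a hyperplane. Then every vertical holomorphic $p$-form $\beta$ on $Y$
lifts to a vertical holomorphic form on $Y_A$.
\end{lemma}

\begin{proof}
If $\PP$ is a point this is Deligne's theorem. Otherwise, call a hyperplane
$H\subset\PP$ good if its pullback $Y_H\subset Y$ is a smooth divisor. Then its
pullback $Y_{A,H}\subset Y_A$ is a deformation of $Y_H$. By Bertini the good
hyperplanes form a nonempty Zariski open set. This set is connected, so the $Y_H$
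are all isotopic, and the kernel $V$ of $H^p(Y,\CC)\to H^p(Y_H,\CC)$ does not
depend on $H$.

If $g$ is a local equation of a good $H$, then a form has zero pullback to
$Y_{A,H}$ if and only if its product with $dg$ is zero modulo $g$. So $\beta$ has
zero pullback to $Y_H$. By Lemma \ref{ker} it has a lift $\beta_A$ with zero
pullback to $Y_{A,H}$ for one good $H$. The class of $\beta_A$ then lies in
$V\otimes A$. Hence for {\it every} good $H$ the pullback of $\beta_A$ to
$Y_{A,H}$ has zero class, and is therefore zero.

Choose homogeneous coordinates $\ell_a$ with $\{\ell_0=0\}$ good, and put
$x_a=\ell_a/\ell_0$. On the open set $\ell_0\neq0$, the form $dx_a\wedge\beta_A$ is zero
modulo $x_a-c$ for all but finitely many $c\in\CC$. The union of these level sets
is dense in $Y$. By induction on the length of $A$ it follows that
$dx_a\wedge\beta_A=0$. So $\beta_A$ is vertical on a dense open set and, by the same
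induction, everywhere.
\end{proof}

\subsection{Cyclic covers}
From now until Sect. 5, $X$ is as in Theorem \ref{main}, of dimension $n$, with
canonical bundle $K$ and K\"ahler form $\omega$. Fix $m\geq2$ such that $K^m$ is
globally generated, and let $\varphi:X\to\PP$ be the morphism given by $|K^m|$.
Its Stein factorization is $f:X\to Z$ followed by a finite map. We regard
$\cV^j$ as a coherent sheaf on $\PP$, namely the direct image of the vertical
$j$-vector fields; this does not change its cohomology. Note that
$\cV^0=\varphi_*\cO_X$. Let $\vartheta$ be the pullback of the Fubini--Study
form.

Let $s\in H^0(K^N)$, $N\geq2$, have smooth, possibly empty, divisor $D$. Then
$$Y=\{w\in K:\ w^N=s\}\stackrel{\rho}{\longrightarrow}X$$
is a compact K\"ahler manifold with an action of $\mu_N$. The cover is \'etale
on $Y^\circ=Y\setminus\rho^{-1}(D)$. The tautological section $w$ of $\rho^*K$
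transforms by a nontrivial character $\chi$. Near $D$ the cover is given by
$y^N=x_1$, and the forms of character $\chi$ are generated over $\cO_X$ by the
$dy\wedge dx_I$ and $y\,dx_J$ with $1\notin I,J$. Hence multiplication by
$w^{N-1}$ is an isomorphism
\begin{equation}\label{cyc}
(\rho_*\Omega^p_Y)^\chi\ \stackrel{\sim}{\to}\
\ker(\Omega^p_X\to\Omega^p_D)\otimes K^{N-1}.
\end{equation}
For $p=n$ the right side is $K^N$. The same holds over $A$, given a lift of $s$ to
$X_A$. Vertical sections correspond to vertical sections, as one can check on
$Y^\circ$.

\begin{lemma}\label{vf}
Every holomorphic vector field $v$ on $X$ is vertical.
\end{lemma}

\begin{proof}
Take $N=m$. The contraction $v\ctr w$ is a section of $\rho^*\Omega^{n-1}_X$. It
gives a holomorphic form on $Y$, which is closed. By Cartan's formula the Lie
derivative $L_vw$ vanishes on $Y^\circ$, so $L_vs=0$. The sections with smooth
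divisor span $H^0(K^m)$, so $v$ kills all ratios of sections of $K^m$.
\end{proof}

\subsection{Direct images}
We include a proof of the following known fact (\cite{T}, \cite[Lemma 2.1]{HW}),
since it is short in our setting.

\begin{propo}\label{take}
Contraction with $\omega^j$ is an isomorphism $\cV^j\to R^j\varphi_*\cO_X$.
\end{propo}

\begin{proof}
For $k\gg0$ the sheaf $R^j\varphi_*\cO_X(k)$ is generated by
$H^j(X,K\otimes L)$, where $L=K^{mk-1}$. Give $L$ a metric whose curvature is a
positive multiple of $\vartheta$. A harmonic $L$-valued $(n,j)$-form can be
written $u=\omega^j\wedge\beta$, where $\beta$ is a constant multiple of $*u$ and
has type $(n-j,0)$. In a unitary frame diagonalizing the curvature, with
eigenvalues $\gamma_a\geq0$, the Bochner--Kodaira--Nakano identity reads
$$0=\|\bar\partial *u\|^2+\int_X\sum_{|J|=j}\Big(\sum_{a\in J}\gamma_a\Big)|u_J|^2.$$
So $\beta$ is holomorphic, and it is divisible by each $dz_a$ with $\gamma_a>0$.
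In other words it is a vertical section of
$\Omega^{n-j}\otimes L=\Lambda^jT\otimes\varphi^*\cO(k)$. This proves surjectivity.

A local section of the kernel restricts, on a general fibre $F$ of $f$, to an
element $\pi\in H^0(\Lambda^jT_F)$ with $\pi\ctr\omega^j=0$ in $H^j(\cO_F)$. On a
finite \'etale cover of $F$ the canonical bundle is trivial, and $\pi$ becomes
a holomorphic form of degree $\dim F-j$ whose class is killed by $\omega^j$. By
hard Lefschetz $\pi=0$. This proves injectivity.
\end{proof}

\section{Lifting}

In this section $X_A$ is an arbitrary deformation of $X$. We argue by induction
along small extensions $0\to\CC\epsilon\to A\to A'\to0$. The first step is to
deform $\varphi$.

\begin{propo}\label{levine}
Every section of $K^m$ lifts to $X_A$.
\end{propo}

\begin{proof}
It suffices to treat a section $s$ with smooth divisor. Let $Y$ be the associated
cover, and suppose $s$ has been lifted to $s'$ on $X_{A'}$. Choose local lifts
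$s_\alpha$ of $s'$ to $X_A$ and write $s_\beta-s_\alpha=\epsilon\,o_{\alpha\beta}$.
We must show that the class of $(o_{\alpha\beta})$ in $H^1(K^m)$ is zero. Under
\eqref{cyc} it corresponds, up to the factor $m$, to the class
$c\in H^1(Y,\Omega^n_Y)^\chi$ of the cocycle
$c_{\alpha\beta}=o_{\alpha\beta}/(m\,w^{m-1})$.

Being \'etale over $X$, the manifold $Y^\circ$ inherits a deformation
$Y^\circ_A$. On it $s_\alpha$ has a unique $m$-th root $w_\alpha$ lifting the
$n$-form $w$, and $w_\beta-w_\alpha=\epsilon\,c_{\alpha\beta}$. Modulo $\epsilon$
the $w_\alpha$ glue to an $n$-form $w'$ on $Y^\circ_{A'}$, which is closed for
degree reasons. So the image of $c$ in $H^{n+1}(Y^\circ,\CC)$ is the image of
$[w']$ under the connecting map of
$$0\to\Omega^\cdot_{Y^\circ}\to\Omega^\cdot_{Y^\circ_A}\to
\Omega^\cdot_{Y^\circ_{A'}}\to0.$$
This sequence resolves the split sequence of constant sheaves
$0\to\CC\to A\to A'\to0$. Hence $c$ vanishes in $H^{n+1}(Y^\circ,\CC)$.

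The kernel of $H^{n+1}(Y,\CC)\to H^{n+1}(Y^\circ,\CC)$ is the image of the Gysin
map from $\rho^{-1}(D)$, so $\mu_m$ acts trivially on it. As $\chi\neq1$, the class
$c$ vanishes in $H^{n+1}(Y,\CC)$. By Hodge theory $c=0$.
\end{proof}

Lifting a basis of $H^0(K^m)$, we get $\varphi_A:X_A\to\PP_A$ with
$\varphi_A^*\cO(1)=K_{X_A}^m$. Let $\cV^j_A$ be the direct image of the sheaf of
vertical $j$-vector fields on $X_A$. The next statement is the main point. Note
that $\varphi_A$ is in no sense locally trivial: both $Z$ and the singular fibres
may change.

\begin{propo}\label{loc}
The map of sheaves $\cV^j_A\to\cV^j$ is surjective.
\end{propo}

\begin{proof}
Take $k\geq1$ such that $\cV^j(k)$ is globally generated, and put $N=mk$. A
global section $\pi$ of $\cV^j(k)$ is a vertical section of
$\Omega_X^{n-j}\otimes K^{N-1}$. Pulling back a general form of degree $k$ on
$\PP$, we obtain a section $s$ of $K^N$ with smooth divisor $D$, together with a
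lift of $s$ to $X_A$. Let $Y_A\to X_A$ be the corresponding cyclic cover.

Since $D$ is locally defined by a function from $\PP$, verticality implies that
$\pi$ has zero pullback to $D$. By \eqref{cyc}, $\pi$ corresponds to a
vertical {\it holomorphic} form on the compact K\"ahler manifold $Y$. By Lemma
\ref{vert} this form has a vertical lift to $Y_A$. The $\chi$-component of that
lift is again a vertical lift. By \eqref{cyc} over $A$, it yields a global section
of $\cV^j_A(k)$ lifting $\pi$.
\end{proof}

By Deligne's theorem the class of $\omega$ lifts to some
$\omega_A\in H^1(\Omega^1_{X_A})$. Contraction with $\omega_A^j$ is a morphism
$\Lambda^jT_{X_A}\to\cO_{X_A}[j]$ in the derived category. Together these give a
morphism
$$\gamma_A:\bigoplus_j\cV^j_A[-j]\to R\varphi_*\cO_{X_A},$$
compatible with reduction to quotients of $A$.

\begin{propo}\label{split}
The morphism $\gamma_A$ is an isomorphism, and
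$H^a(\PP,\cV_A^j)\to H^a(\PP,\cV^j)$ is surjective for all $a,j$.
\end{propo}

\begin{proof}
Consider the commutative diagram with exact rows
$$\begin{CD}
0@>>>\cV^j@>\epsilon>>\cV^j_A@>>>\cV^j_{A'}\\
@. @VVV @VVV @VVV\\
{} @. R^j\varphi_*\cO_X@>\epsilon>>R^j\varphi_*\cO_{X_A}@>>>R^j\varphi_*\cO_{X_{A'}}.
\end{CD}$$
By Proposition \ref{loc}, generators of a stalk of $\cV^j$ lift to $\cV^j_A$.
Using the top row and induction on length, we see that the images of these lifts
generate the stalk of $\cV^j_{A''}$ for every quotient $A''$ of $A$. In particular
$\cV^j_A\to\cV^j_{A'}$ is onto. The outer vertical maps are bijective, by
Proposition \ref{take} and induction. Hence the bottom right map is onto for all
$j$, and the bottom row is short exact. So the middle vertical map is bijective.

Taking hypercohomology, we get decompositions
\begin{equation}\label{dec}
H^k(\cO_{X_A})=\bigoplus_{a+j=k}H^a(\PP,\cV^j_A)\ctr\omega_A^j,
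\end{equation}
compatible with reduction modulo $\fm_A$. The map $H^k(\cO_{X_A})\to H^k(\cO_X)$ is
onto, so it is onto on each summand.
\end{proof}

\begin{corol}\label{lift}
Every element of $H^0(T_X)$ lifts to $H^0(T_{X_A})$, and every element of $\fu$
lifts to $H^1(T_{X_A})$.
\end{corol}

\begin{proof}
The first assertion follows from Lemma \ref{vf} and Proposition \ref{split}. For
the second, both factors in \eqref{defu} lift, by Proposition \ref{split} and
Deligne's theorem.
\end{proof}

\section{The Kuranishi space}

We now prove Theorem \ref{main}. Let $p:{\mathfrak X}\to M$ be the Kuranishi
family; we shrink $M$ freely. Put $R=\cO_{M,0}$. For a vector bundle $\mathcal E$
on $\mathfrak X$ there is a complex
$$E^0\stackrel{d^0}{\to}E^1\stackrel{d^1}{\to}E^2\to\cdots$$
of finite free $\cO_M$-modules, with differentials vanishing at $0$, such that
$E^\cdot\otimes\mathcal F$ computes $R^\cdot p_*(\mathcal E\otimes p^*\mathcal F)$
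functorially in the coherent sheaf $\mathcal F$ \cite[Ch. III]{BS}. If all
sections of $\mathcal E|_X$ lift over each $R/\fm^k$, then $d^0=0$ by Nakayama and
Krull. By Proposition \ref{levine} this applies to the $m$-th power of the
relative canonical bundle. So $K^m_{X_t}$ is globally generated for $t$ near $0$.
Since $X_t$ is also K\"ahler, it satisfies the hypotheses of the theorem.

\begin{lemma}\label{field}
For all $t$ near $0$, the germ $(M,t)$ is the Kuranishi space of $X_t$. Every
element of $\fu\subseteq T_0M$ is the value of a holomorphic vector field on $M$.
\end{lemma}

\begin{proof}
Take $\mathcal E=T_{\mathfrak X/M}$. By Corollary \ref{lift}, $d^0=0$. Hence
$R^1p_*(\mathcal E\otimes p^*\mathcal F)=\Hom(Q,\mathcal F)$, where $Q$ is the
cokernel of the transpose of $d^1$. The Kodaira--Spencer map
$$\Hom(\Omega_M,\mathcal F)\to\Hom(Q,\mathcal F)$$
is thus induced by a homomorphism $\kappa:Q\to\Omega_M$. The Kodaira--Spencer map is
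injective for $\mathcal F=R/\fm$, so $\kappa$ is surjective at $0$. It is
surjective for every $R$-module $\mathcal F$ of finite length, by versality
applied to the extensions $R/\fm^k\oplus\mathcal F\to R/\fm^k$. So each projection
$Q\to Q/\fm^kQ$ factors through $\kappa$, and $\kappa$ is injective at $0$.
Therefore $\kappa$ is an isomorphism near $0$. In particular
$T_tM\simeq H^1(T_{X_t})$, which together with versality at $t$ gives the first
assertion.

The vector fields on $M$ are now identified with $\ker d^1$. By Corollary
\ref{lift}, an element of $\fu$ has for each $k$ a lift $v\in E^1$ with
$d^1v\in\fm^kE^2$. For large $k$, Artin--Rees gives $v'\in\fm E^1$ with
$d^1v'=d^1v$. Then $v-v'$ is the required vector field.
\end{proof}

If a germ of complex space carries $e$ vector fields with independent values,
then composing their flows identifies it with the product of a transversal slice
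and $\CC^e$ \cite[2.12]{F}. Applying this to a basis of $\fu$, we obtain
$$M\simeq M_0\times\CC^e,$$
where $S=\{0\}\times\CC^e$ has tangent space $\fu$. By \eqref{dec},
\begin{equation}\label{h2}
H^2(\cO_X)=H^2(\cO_Z)\ \oplus\ H^1(\cV^1)\ctr\omega\ \oplus\
H^0(\cV^2)\ctr\omega^2,
\end{equation}
and the last two summands lie in $\fu\ctr\omega$. This proves part (i).

For $t\in S$ the germ $(M,t)$ is isomorphic to $(M,0)$, and it is the Kuranishi
space of $X_t$. So part (ii) follows from the next proposition; cf.
\cite[Section 4]{HW}.

\begin{propo}\label{proj}
There are points $t\in S$ arbitrarily close to $0$ with $X_t$ projective.
\end{propo}

\begin{proof}
Let $h=c_1(K^m)$, $d=\dim Z$ and $r=n-d$. As $d$ is the largest integer with
$h^d\neq0$, it is the same for all $X_t$. We use Moishezon's theorem that a
K\"ahler manifold bimeromorphic to a projective one is projective. It settles the
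case $r=0$, so assume $r>0$.

Let $W\subseteq H^2(X,\CC)$ be the kernel of multiplication by $h^{d-1}$ if
$d\geq1$, and let $W=0$ if $d=0$. This is a Hodge substructure for every $t$. The
numbers $\dim W_t^{p,q}$ are upper semicontinuous with constant sum, so they are
constant. Hence the spaces $H^{0,2}(X_t)/W^{0,2}_t$ form a holomorphic vector
bundle on $S$. Each $\lambda\in H^2(X,\RR)$ defines a section $s_\lambda$ of this
bundle. The section $s_\omega$ vanishes at $0$, and by Griffiths' formula its
derivative there is $\xi\mapsto\pm\,\xi\ctr\omega$.

The summand $H^2(\cO_Z)$ in \eqref{h2} lies in $W^{0,2}_0$. Indeed it is zero if
$d=0$, and otherwise its product with $h^{d-1}$ factors through
$H^{d+1}(\PP,\varphi_*\cO_X\otimes\Omega_\PP^{d-1})=0$. So the derivative of
$s_\omega$ is surjective. Consequently, for a {\it rational} class $\lambda$ close
to $\omega$, the section $s_\lambda$ has a zero $t$ close to $0$. On $X_t$ we then
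have
$$\lambda=\alpha+\sigma+\bar\sigma,$$
where $\sigma\in W$ is a holomorphic $2$-form, and $\alpha$ is a $(1,1)$-class close
to $\omega$, hence a K\"ahler class.

Resolve the Iitaka fibration of $X_t$ to a morphism $g:\tilde X\to\tilde Z$, with
$\tilde Z$ smooth projective and $\tilde X\to X_t$ a sequence of blowups with smooth
centres. We keep the same names for classes pulled back to $\tilde X$. Let $c>0$ be
the integral of $\alpha^r$ over a general fibre of $g$.

We claim that $\sigma=g^*\sigma_0$ for a holomorphic form $\sigma_0$ on
$\tilde Z$. We may assume $d\geq1$. With $\vartheta$ the pulled back
Fubini--Study form on $X_t$, the nonnegative form
$\sigma\wedge\bar\sigma\wedge\vartheta^{d-1}\wedge\alpha^{r-1}$ has integral zero.
Thus the product of $\sigma$ with any $d-1$ one-forms from the base vanishes. Over
a dense Zariski open subset of $\tilde Z$ this makes $\sigma$ a section of
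$g^*\Omega^2_{\tilde Z}$, hence the pullback of a form $\sigma_0$. There
$\sigma_0$ agrees with $c^{-1}g_*(\sigma\wedge\alpha^r)$, which is a closed
$(2,0)$-current on $\tilde Z$ and so is holomorphic. This proves the claim.

It follows that $c=g_*(\lambda^r)$ is rational, and that
$$\nu:=\frac{g_*(\lambda^{r+1})}{(r+1)c}=\sigma_0+\bar\sigma_0+\beta$$
is a rational class, where $\beta=g_*(\alpha^{r+1})/((r+1)c)$ is real of type
$(1,1)$. Choose an ample class $L$ on $\tilde Z$ with $L-\beta$ K\"ahler, and an
exceptional $\QQ$-divisor $E$ on $\tilde X$ with $\alpha-E$ K\"ahler. Then
$$\lambda-E+g^*(L-\nu)=(\alpha-E)+g^*(L-\beta)$$
is a rational K\"ahler class. By Kodaira's theorem $\tilde X$ is projective, and
so is $X_t$.
\end{proof}

Finally, let $t\in M$ be any point near $0$. By Lemma \ref{field} and part (ii)
applied to $X_t$, the germ $(M,t)$ is isomorphic to the Kuranishi space of a
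projective manifold. By Lemma \ref{abs}, $\cO_{M,t}$ is absolute. Proposition
\ref{crit} now gives part (iii), and the proof of Theorem \ref{main} is complete.

\medskip
{\bf Remark} Part (ii) needs the hypothesis on $K_X$. Voisin \cite{Vo} has
constructed blowups of complex tori that do not even have the homotopy type of a
projective manifold.

\section{Generalizations}

The last step of the proof treats the fibres of the Kuranishi family one at a
time, and different fibres may be handled by different means.

\begin{theorem}
Let $X$ be a compact complex manifold. Suppose each sufficiently small
deformation $X_t$ of $X$, including $X$ itself, has one of the following
properties:

(i) it is unobstructed;

(ii) it is projective;

(iii) it is obtained from a K\"ahler manifold with semiample canonical bundle by
a finite, possibly empty, sequence of blowups of points.

\noindent Then the Kuranishi space of $X$ is $\QQ$-algebraic.
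\end{theorem}

\begin{proof}
By versality at $t$, the completion of $\cO_{M,t}$ is a power series ring over the
deformation ring of $X_t$. By Proposition \ref{crit} it suffices to show that
the latter is absolute. This is clear in case (i), and in case (ii) it is Lemma
\ref{abs}. Deformations of the blowup of a manifold $Y$ at a point are the same as
deformations of $Y$ together with the point (cf. \cite{Ho}), and the point deforms
without obstruction. So the deformation ring of the blowup is a power series ring
over that of $Y$. Case (iii) thus follows from Theorem \ref{main}(ii) and Lemma
\ref{abs}.
\end{proof}

{\it Examples}

$5.a$. Every compact K\"ahler surface has a $\QQ$-algebraic Kuranishi space.
Indeed, its small deformations are K\"ahler. Those of negative Kodaira dimension
have $h^{2,0}=0$ and are projective, and the others fall under (iii).

$5.b$. Let $X$ be a minimal K\"ahler surface of Kodaira dimension one. Its
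deformations may be obstructed \cite{Ka}. Nevertheless, by Theorem
\ref{main}(i) its Kuranishi space always has a smooth factor of dimension
$p_g(X)$, tangent to the twists of the elliptic fibration by translations.

\medskip
We expect the Kuranishi space of every compact K\"ahler manifold to be
$\QQ$-algebraic. By Proposition \ref{crit}, this would follow if the deformation
ring of every compact K\"ahler manifold were absolute.

\end{document}
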